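\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\renewcommand{\SS}{\mathbb S}\newcommand{\J}{\mathbb J}
\newcommand{\h}{\mathtt h}\newcommand{\e}{\varepsilon}\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}\newcommand{\Lm}{\Lambda}\newcommand{\lm}{\lambda}
\newcommand{\g}{\gamma}\newcommand{\s}{\sigma}\newcommand{\pa}{\partial}\newcommand{\ii}{\mathrm i}
\newcommand{\mD}{\mathcal D}\newcommand{\mL}{\mathcal L}\newcommand{\mW}{\mathcal W}
\newcommand{\mZ}{\mathcal Z}\newcommand{\mH}{\mathcal H}\newcommand{\mG}{\mathcal G}
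\newcommand{\Op}{\mathrm{Op}}\newcommand{\diag}{\mathrm{diag}}\newcommand{\app}{\mathrm{app}}
\newcommand{\bb}{\mathbf b}\newcommand{\cc}{\mathbf c}\newcommand{\ww}{\mathfrak w}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Time quasi-periodic standing gravity water waves\\ at a prescribed depth, finite or infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We construct small, linearly stable, time quasi-periodic standing waves for the two-dimensional pure gravity water waves equations at a prescribed depth. The only parameters are the amplitudes. For any finite set of excited modes, the admissible amplitudes have density one at the origin, provided that the depth avoids a bounded countable set which contains no algebraic number. The same holds in infinite depth if the excited wave numbers have distinct square-free parts. Consequently, quasi-periodic standing waves with any number of frequencies exist at \emph{every} depth $\h\in(0,\infty]$. The proof needs no Diophantine property of the linear frequencies, and it allows infinitely many exact resonances with the normal modes.
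\\[2mm]
{\it Keywords:} water waves, standing waves, KAM for PDEs, Birkhoff normal form, infinite depth.

\tableofcontents

\section{Introduction}

Take a two-dimensional perfect fluid of depth $\h\in(0,\infty]$, in irrotational motion under gravity $1$ and $2\pi$-periodic in $x$. The elevation $\eta$ of its surface and the trace $\psi$ of its velocity potential solve the system of Zakharov \cite{Z} and Craig--Sulem \cite{CS},
\begin{equation}\label{WW}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},
\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator. As usual $\eta$ has zero mean and $\psi$ is defined up to a constant. We write \eqref{WW} as $\pa_tu=X(u)$ with $u=(\eta,\psi)$. The Hamiltonian is $H=\frac12\int_\T(\eta^2+\psi\,G(\eta)\psi)\,dx$, and the velocity at the surface is $(V,B)$, with
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x .
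\]
A \emph{standing wave} is a solution which is even in $x$, with $\eta$ even and $\psi$ odd in $t$. The linear frequencies are
\[
\Om_j=\sqrt{j\tanh(\h j)},\quad j\ge1\qquad(\Om_j=\sqrt j\ \text{ if }\h=\infty).
\]

Baldi, Berti, Haus and Montalto \cite{BBHM} proved that a small linear standing wave with finitely many modes persists as a quasi-periodic solution of \eqref{WW} for all the depths in a Cantor set of asymptotically full measure. That set depends on the amplitudes and is not explicit. Fubini's theorem yields many amplitudes for most depths. It does not tell whether a given depth, say $\h=1$, carries any quasi-periodic standing wave, and it says nothing about $\h=\infty$. We address both questions.

\subsection{Main result}

Fix a set of tangential sites $\SS=\{j_1<\dots<j_\nu\}\subset\{1,2,\dots\}$ and put $\om^0=(\Om_{j_1},\dots,\Om_{j_\nu})$.

\begin{definition}\label{def:pair}
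We call $(\h,\SS)$ a \emph{KAM pair} if there is an invertible $\nu\times\nu$ matrix $\mathsf A$ with the following property. For each $s\in\mathbb N$ there is a Borel set $\mathcal A\subset\R_+^\nu$ of density one at the origin,
\[
\lim_{\delta\to0}\frac{|\{a\in\mathcal A:|a|<\delta\}|}{|\{a\in\R_+^\nu:|a|<\delta\}|}=1,
\]
such that for all $a\in\mathcal A$ the vector $\om=\om^0+\mathsf A(a_1^2,\dots,a_\nu^2)$ is Diophantine and \eqref{WW} has a standing wave solution $u(\om t,x)$ with $u\in H^s(\T^{\nu+1})$ and
\[
u(\ph,x)=\sum_{i=1}^\nu a_i\begin{pmatrix}\cos\ph_i\\-\Om_{j_i}^{-1}\sin\ph_i\end{pmatrix}\cos(j_ix)+\mathsf r(\ph,x),
\qquad\|\mathsf r\|_{H^s}\le|a|^{1/2}\min_ia_i .
\]
\end{definition}

\begin{theorem}\label{thm:main}{\bf (KAM at a prescribed depth)}
Let $\SS$ be any finite set of sites.
\begin{itemize}
\item[(i)] There is a bounded countable set $\mathcal E_\SS\subset(0,\infty)$, with finitely many accumulation points in $\R$, such that $(\h,\SS)$ is a KAM pair for every finite $\h\notin\mathcal E_\SS$. If $\h\in\mathcal E_\SS$, then $e^\h$ is an algebraic number.
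\item[(ii)] If $j_1,\dots,j_\nu$ have pairwise distinct square-free parts, then $(\infty,\SS)$ is a KAM pair, with frequencies $\om_i=\sqrt{j_i}\,(1-j_i^2a_i^2/8)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}{\bf (Every depth)}
\begin{itemize}
\item[(a)] If $\h$ or $\h/\pi$ is algebraic, then $(\h,\SS)$ is a KAM pair for every $\SS$.
\item[(b)] If $\h$ is any finite depth and $\SS$ is any finite set, then $(\h,n\SS)$ is a KAM pair for all large integers $n$.
\item[(c)] For every $\h\in(0,\infty]$ and every $\nu\ge1$, system \eqref{WW} has arbitrarily small quasi-periodic standing waves with $\nu$ rationally independent frequencies.
\end{itemize}
\end{corollary}

\begin{proof}
In (a), $e^\h$ is transcendental by the theorems of Lindemann and Gelfond--Schneider. For (b), note that $n\h\notin\mathcal E_\SS$ for large $n$. If $(\eta,\psi)$ solves \eqref{WW} at depth $n\h$, then $(n^{-1}\eta,n^{-3/2}\psi)(\sqrt n\,t,nx)$ solves it at depth $\h$. Part (c) follows from (b) and from Theorem \ref{thm:main}(ii).
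\end{proof}

We add three comments.
\begin{itemize}
\item[$(i)$] Theorem \ref{thm:main} covers depths for which $\om^0$ is a Liouville vector. We only use that $\om^0$ satisfies no short integer relation.
\item[$(ii)$] In infinite depth the linear problem is completely resonant, since $m\Om_j=\Om_{m^2j}$. The hypothesis of Theorem \ref{thm:main}(ii) says exactly that the \emph{tangential} frequencies are rationally independent. The resonances with the normal modes remain.
\item[$(iii)$] We do not decide what happens for $\h\in\mathcal E_\SS$, nor for sites with equal square-free parts when $\h=\infty$. In particular we do not prove that an exceptional set is necessary. The regularity $s$ is arbitrary but finite.
\end{itemize}

\noindent{\bf Linear stability.}
Along a solution, we measure a variation $\hat u=(\hat\eta,\hat\psi)$ by $\|\hat u\|_*=\|\hat\eta\|_{H^{s-1/4}}+\|\hat\psi-B\hat\eta\|_{\dot H^{s+1/4}}$.

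\begin{theorem}\label{thm:stab}{\bf (Linear stability)}
The solutions of Theorem \ref{thm:main} can be chosen linearly stable, in the following sense. Every solution $\hat u$ of the linearized equations which is even in $x$ splits as
\[
\hat u(t)=\sum_i\theta_i(t)(\pa_{\ph_i}u)(\om t)+\hat u^\flat(t),\qquad
\sup_{t\in\R}\big(|\dot\theta(t)|+\|\hat u^\flat(t)\|_*\big)\le C\|\hat u(0)\|_* .
\]
\end{theorem}

For the waves of Corollary \ref{cor}(b), this gives stability under perturbations of period $2\pi/n$.

\medskip\noindent{\bf Earlier work.}
Time-periodic standing gravity waves were obtained by Plotnikov--Toland \cite{PT} in finite depth. In infinite depth they are due to Iooss--Plotnikov--Toland \cite{IPT} and Iooss--Plotnikov \cite{IP}, after the formal construction of Amick--Toland \cite{AT}. Alazard--Baldi \cite{AB} treated the gravity-capillary case.

Most quasi-periodic results move a physical parameter. This is the surface tension in Berti--Montalto \cite{BM} and Berti--Franzoi--Maspero \cite{BFM1}, and the vorticity in \cite{BFM2}. It is the depth in \cite{BBHM} and in the three-dimensional result of Feola--Montalto--Terracina \cite{FMT}.

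The closest result without such parameters is that of Feola--Giuliani \cite{FG}, who construct quasi-periodic \emph{traveling} waves in infinite depth for generic sites. They assume that $j$ and $-j$ are never both excited, which rules out standing waves. To our knowledge, quasi-periodic standing gravity waves were known neither in infinite depth nor at any specified finite depth.

\subsection{Ideas of the proof}

Following Kuksin--P\"oschel \cite{KP} and Baldi--Berti--Montalto \cite{BBM}, we move the frequencies through the quartic Birkhoff normal form. For amplitudes of size $\e$ they move by $O(\e^2)$ only. Hence the Diophantine constant $\g$ must be $o(\e^2)$, and we take $\g=\e^{5/2}$. The scheme of \cite{BBHM} instead needs $\e\g^{-\kappa}\ll1$ with $\kappa$ large.

\medskip\noindent{\bf Taylor expansions.}
We start from a formal solution of very high order. Its coefficients are trigonometric polynomials, so they see only finitely many divisors $\om\cdot\ell$, all of size one. Only the Taylor remainders pay the price $\g^{-1}$. Each inversion of $\om\cdot\pa_\ph$ therefore shortens the expansion by three orders, but does not enlarge its leading terms.

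\medskip\noindent{\bf The linearized operator.}
The reduction up to smoothing remainders follows the plan of \cite{BBHM}, with flows of order $1/2$ as in \cite{AB,BM}. We take the horizontal displacement of the surface particles as an extra unknown, in the spirit of the Lagrangian approach of \cite{PT}. This removes the transport term without a separate iteration. The terms of size $\e^2$ are identified by uniqueness of the normal form, an idea used in \cite{BFP,FGP,FG}. The angles are decoupled by a frame tangent to the torus, as in Berti--Bolle \cite{BB}.

\medskip\noindent{\bf Non-degeneracy.}
The normal form coefficients are algebraic functions of $e^{-2\h}$, so it is enough to check the twist conditions at $\h=\infty$. There the normal form of Dyachenko--Zakharov \cite{DZ} and Craig--Worfolk \cite{CW} becomes diagonal on standing waves. This also splits all the exact resonances of infinite depth at order $\e^2$.

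\medskip\noindent{\bf Notation.}
We put $D=-\ii\pa_x$, $\mD=\om\cdot\pa_\ph$ and $\br n=(1+|n|^2)^{1/2}$. The Hilbert transform is $\mH$ and the mean in $\ph$ is $\br f_\ph$. By $\mD^{-1}f$ we denote the solution $v$ of $\mD v=f-\br f_\ph$ with $\br v_\ph=0$. Constants in $\lesssim$, and the smallness of $\e$, may depend on $\h$, $\SS$, the Sobolev indices and the cube $\Xi$ of Section \ref{sec:app}. They never depend on the parameter $\Lm$ below or on the step of an iteration. Losses of derivatives, denoted by $r$, never depend on the high index $S$ below.

\section{Functional setting}

\subsection{Coordinates and symmetries}

Write $\eta=\sum_{j\ge1}q_je_j$ and $\psi=\sum_{j\ge1}p_je_j$ with $e_j=\cos(jx)/\sqrt\pi$, and set
\begin{equation}\label{z}
z_{\pm j}=\tfrac1{\sqrt2}\big(\Om_j^{-1/2}q_j\pm\ii\,\Om_j^{1/2}p_j\big),\qquad\lm_{\pm j}=\pm\Om_j .
\end{equation}
We identify $u$ with $z$. The linear system reads $\dot z_j+\ii\lm_jz_j=0$, and
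\begin{equation}\label{gap}
|\lm_j-\lm_k|\gtrsim|j|^{-1/2}+|k|^{-1/2}\qquad(j\ne k).
\end{equation}
A real function $u(\ph,x)$ is \emph{reversible} if $\eta$ is even and $\psi$ is odd in $\ph$. Equivalently, the Fourier coefficients $z_j(\ell)$ are real.

A family of operators $R(\ph)$ has entries $R_{jk}(\ell)$. All our operators map real functions to real functions. Changes of variables will have real entries (they preserve reversibility), and linearized vector fields will have imaginary entries (they are reversible). A matrix is \emph{banded} if $|\ell|$ and $||j|-|k||$ are bounded on its support.

\subsection{Regular maps}

Let $\|\cdot\|_\s$ be the Sobolev norm on a torus. For a large index $S$, fixed in Section \ref{sec:NM}, and a free parameter $\Lm\in[1,\infty]$, put
\[
\|u\|_{\s,\Lm}=\|u\|_\s+\Lm^{-1}\|u\|_{\s+S},\qquad\ww_\s(n)=\br n^\s(1+\Lm^{-1}\br n^S).
\]
This norm is equivalent to the $\ell^2$ norm of the Fourier coefficients with weight $\ww_\s$. Moreover $\ww_\s(n+n')\lesssim\ww_\s(n)\ww_\s(n')$. Bounds which are uniform in $\Lm$ are a convenient way to write tame estimates.

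\begin{definition}
A map $\Phi$, defined near $0$ in $C^\infty$, is \emph{regular} if for all $\s,n$ there is $r$ such that, for every $S$ and all $c$ with $\|c\|_{r,\Lm}$ small,
\[
\|d^n\Phi(c)[c_1,\dots,c_n]\|_{\s,\Lm}\lesssim\textstyle\prod_i\|c_i\|_{r,\Lm}.
\]
\end{definition}

A smooth tame map in the sense of Hamilton \cite{H} is regular: apply its tame estimates to directions normalized in $\|\cdot\|_{r,\Lm}$. This covers products, composition with smooth functions, composition with diffeomorphisms close to the identity, and their inversion \cite[Part II]{H}. Compositions of regular maps are regular.

\begin{lemma}\label{lem:DN}{\bf (Dirichlet--Neumann operator)}
Let $\kappa=x+\beta(\ph,x)$ and $\kappa^*f=f(\ph,\kappa)$. Then $\kappa^*\mH(\kappa^*)^{-1}-\mH$ and $G(\eta)-G(0)$ are integral operators in $x$. Their kernels on $\T^{\nu+2}$ are regular functions of $\beta$ and of $\eta$ respectively.
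\end{lemma}

\begin{proof}
The first kernel is $-\frac1\pi\pa_{x'}\log\big(\sin\frac{\kappa(x)-\kappa(x')}2/\sin\frac{x-x'}2\big)$, which is smooth tame in $\beta$. For the second we use the conformal representation of \cite[Appendix A]{BBHM}, and of \cite[Section 2.4]{BM} if $\h=\infty$. It states that, with $\kappa=x+\mathsf p$,
\[
G(\eta)=\pa_x(\kappa^*)^{-1}\mH\tanh((\h+c)|D|)\kappa^*,\qquad
c=\br{\kappa^*\eta}_x,\qquad\mathsf p=\mH\coth((\h+c)|D|)\kappa^*\eta .
\]
The right side of the last equation is smooth tame in $(\eta,\mathsf p)$. Its derivative in $\mathsf p$ is an operator of order zero, small with $\eta$, and the identity minus this operator has a tame inverse, as shown there. By the implicit function theorem of \cite{H}, $\mathsf p$ and $c$ are smooth tame in $\eta$. Finally $\tanh((\h+c)|D|)-1$ has a smooth kernel which depends smoothly on $c$.
\end{proof}

\subsection{Pseudo-differential operators and flows}

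Let $Y^m_\s$ be the $\ell^2$ space with weight $\ww_\s(\ell,j)|j|^{m/2}$. An operator $R(c)$ is \emph{regular of order $d$} if for all $\s,m,n$ there is $r$ such that, for every $S$ and $\|c\|_{r,\Lm}$ small,
\[
\|d^nR(c)[c_1,\dots,c_n]\|_{Y_\s^{m+d+n}\to Y^m_\s}\lesssim\textstyle\prod_i\|c_i\|_{r,\Lm}.
\]
Thus $\Om=\diag(\Om_j)$ has order $1$, $|D|$ has order $2$, and each derivative in $c$ may cost one order. Orders add under composition. For a complex function $c(\ph,x)$, let $\Op(c)$ be the matrix with entries $\hat c(\ell,j-k)$, $j,k\ge1$.

\begin{lemma}\label{lem:calc}
\begin{itemize}
\item[(i)] $\Op(c)$ is regular of order $0$. The matrix $\hat c(\ell,j+k)$, and the integral operator with kernel $c(\ph,x,x')$, are regular of every order.
\item[(ii)] For real $d,d'$ and every $n_*$, up to a regular operator of order $d+d'-2n_*$,
\[
\Op(c)\Om^d\,\Op(c')\Om^{d'}=\sum_{n<n_*}\binom{d/2}{n}\Op(c\,D^nc')\,\Om^{d+d'-2n}.
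\]
In particular a commutator gains two orders.
\item[(iii)] For $|t|\le1$, $e^{t\mW}$ is regular of order $0$ if $\mW=\ii\,\Op(c)\Om$ with $c$ real. The same holds if $\mW$ is a block matrix of operators $\Op(c)\Om^d$ with $d\le0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the submultiplicativity of $\ww_\s$ and Young's inequality. For (ii), since $\Om_k^2-k$ decays exponentially, we have for $l,k\geq1$
\[
\Om_l^d=\sum_{n<n_*}\binom{d/2}{n}(l-k)^n\Om_k^{d-2n}+O\big(k^{d/2-n_*}\br{l-k}^C\big).
\]
Insert this in the matrix product, where $l$ is the summation index. The missing terms $l\le0$ have $|l-k|\ge k$, so they are of every order. Conclude as in (i).

For (iii), let $\mathfrak v$ be the weight of $Y^m_\s$ and put $n=(\ell,j)$, $n'=(\ell',k)$. Twice the symmetric part of $\mathfrak v\,\ii\Op(c)\Om\,\mathfrak v^{-1}$ has entries
\[
\ii\,\hat c(n-n')\Big[\Om_k\frac{\mathfrak v(n)}{\mathfrak v(n')}-\Om_j\frac{\mathfrak v(n')}{\mathfrak v(n)}\Big].
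\]
If $|n-n'|\le k/2$, the bracket is $O(|n-n'|k^{-1/2})$, because $|\nabla\log\mathfrak v|\lesssim1/k$ on the segment. Otherwise $j,k\lesssim|n-n'|$ and the bracket is $O(\ww_{\s+|m|+1}(n-n'))$. So the symmetric part is bounded, and the energy estimate bounds the flow on $Y^m_\s$. For $d\le0$ the generator itself is bounded. The derivatives in $c$ are given by Duhamel's formula, and each of them inserts one operator of order at most $1$.
\end{proof}

\subsection{Matrix norms}

Fix an integer $\s_*$. Let $\rho(\ell,j,k)$ be the maximum of $\sup_{\ell'}\ww_\s(\ell+\ell',j)/\ww_\s(\ell',k)$ over $\s\in\{0,\dots,\s_*\}$ and over the two values $\Lm$ and $\infty$ of the parameter. Then $\rho\ge1$ and $\rho(\ell+\ell',j,k)\le\rho(\ell,j,l)\rho(\ell',l,k)$. Define
\[
|R|_b=\sum_{\ell,j,k}\br{\ell,j,k}^b\rho(\ell,j,k)|R_{jk}(\ell)| .
\]
We have $|RR'|_0\le|R|_0|R'|_0$ and $|RR'|_b\lesssim|R|_b|R'|_0+|R|_0|R'|_b$. The norm $|R|_0$ controls $R$ for $\|\cdot\|_{\s,\Lm}$ and $\|\cdot\|_\s$, and $R(\ph)$ on $H^\s_x$, for all $\s\le\s_*$.

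Conversely, testing on exponentials gives
\begin{equation}\label{conv}
|R|_b\lesssim\max_{|\alpha|\le b'}\|\pa_\ph^\alpha R\|_{Y_\s^{-2b'}\to Y_\s^{2b'}},\qquad b'=b+\nu+3,
\end{equation}
where the maximum also runs over the above weights. Suppose that $R(c)$ is regular of order $-6b'$ and commutes with translations in $\ph$, so that $\pa_\ph R(c)=dR(c)[\pa_\ph c]$. Then \eqref{conv} shows that $R$ and its first four derivatives in $c$ are bounded in $|\cdot|_b$.

\section{Birkhoff normal form and transversality}\label{sec:BNF}

In the variables \eqref{z}, $H=\sum_{j\ge1}\Om_j|z_j|^2+H_3+H_4+\cdots$ has real coefficients. A monomial $z_{i_1}\cdots z_{i_n}$ occurs only if $\pm i_1\pm\dots\pm i_n=0$ for some choice of signs. Since $\Om_j$ is increasing and strictly subadditive, no cubic monomial is resonant. Hence a formal symplectic, reversibility preserving map $z=\mathcal B(\zeta)$ transforms $H$ into
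\begin{equation}\label{BNF}
\sum_{j\ge1}\Om_jI_j+Z_4+O(\zeta^5),\qquad Z_4=\tfrac12\sum_{j,k\ge1}T_{jk}I_jI_k+Z_4',\qquad I_j=|\zeta_j|^2 .
\end{equation}
Here $T_{jk}=T_{kj}$, and $Z_4'$ collects the resonant monomials which are not products of actions. By the selection rule, each homogeneous term of $\mathcal B$ and of the new vector field maps trigonometric polynomials in $(\ph,x)$ to trigonometric polynomials. We use $\mathcal B$ only in this formal way.

Let $\mathbb A$ be the ring of real analytic functions of $q=e^{-2\h}\in[0,1)$ which are algebraic over $\mathbb Q(q)$. A nonzero $f\in\mathbb A$ has finitely many zeros, all algebraic, since they are roots of the constant term of its minimal polynomial.

\begin{lemma}\label{lem:T}{\bf (The quartic coefficients)}
We have $\pi T_{jk}\in\mathbb A$. For $\h=\infty$, $Z_4'=0$ and $T_{jk}=-\delta_{jk}\,j^3/(4\pi)$. For fixed $k$ and $\h_0>0$, uniformly in $\h\in[\h_0,\infty]$,
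\begin{equation}\label{Tasym}
T_{jk}=\bb_k\Om_j+O(j^{-1/2}),\qquad\bb_k=\frac{(k^2-\Om_k^4)(3k^2+\Om_k^4)}{16\pi\,\Om_k^3}.
\end{equation}
\end{lemma}

\begin{proof}
With $G_0=G(0)$, the expansion of \cite{CS} gives
\[
H_3=\tfrac12\int\eta\big(\psi_x^2-(G_0\psi)^2\big),\qquad
H_4=\tfrac12\int\big(\eta^2\psi_{xx}G_0\psi+(\eta G_0\psi)\,G_0(\eta G_0\psi)\big).
\]
The coefficients of $\sqrt\pi H_3$ and $\pi H_4$ lie in $\mathbb A$, and the cubic divisors are invertible in $\mathbb A$. Hence $\pi T_{jk}\in\mathbb A$.

For $\h=\infty$ and without parity, the quartic normal form is known \cite{DZ,CW}; see \cite[Section 1]{BFP}. In the complex variables $v_k$ associated with the basis $e^{\ii kx}/\sqrt{2\pi}$, it equals
\[
\frac1{4\pi}\sum_k|k|^3\big(|v_k|^4-2|v_k|^2|v_{-k}|^2\big)
+\frac1\pi\sum_{kl>0,\ |l|<|k|}|k|\,l^2\big(|v_k|^2-|v_{-k}|^2\big)|v_l|^2 .
\]
Its construction commutes with restriction to the invariant symplectic subspace of even functions, where $v_k=v_{-k}=\zeta_k/\sqrt2$. There the second sum vanishes and the first is $-\frac1{8\pi}\sum_{k\geq 1}k^3I_k^2$.

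We now prove \eqref{Tasym}; see \cite{MF} for related computations. Let $j>2k$, $W=\Om_j$, $w=\Om_k$ and $\varkappa=(4\pi)^{-1/2}$. Consider the linear motion $q_j=\sqrt{2WI_j}\cos\theta_j$, $p_j=-\sqrt{2I_j/W}\sin\theta_j$, and the same for $k$. By second order averaging, $T_{jk}I_jI_k$ is the sum of two terms. One is the mean of the part of $H_4$ of degree two in each mode. The other is one half of the mean of the cubic terms which couple $j,k$ with $n=j+\varsigma k$, $\varsigma=\pm1$, evaluated on the forced response of the modes $n$.

These cubic terms are $q_nF_1+p_nF_2$, where
\[
F_1=-\varkappa(\varsigma jk+W^2w^2)p_jp_k,\qquad
F_2=\varkappa(\varsigma kn-w^2\Om_n^2)q_jp_k+\varkappa(jn-W^2\Om_n^2)q_kp_j .
\]
For $\varsigma'=\pm1$, consider the components $f_1\cos(\theta_j+\varsigma'\theta_k)$ of $F_1$ and $f_2\sin(\theta_j+\varsigma'\theta_k)$ of $F_2$. They have frequency $\varpi=W+\varsigma'w$. Solving $\dot q_n=\Om_n^2p_n+F_2$, $\dot p_n=-q_n-F_1$, we find that they contribute
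\[
\frac{\Om_n^2f_1^2-2\varpi f_1f_2+f_2^2}{4(\varpi^2-\Om_n^2)} .
\]
Up to exponentially small errors we may put $W^2=j$ and $\Om_n^2=n$. Let $d=\varsigma k-w^2$, $e=\varsigma k+w^2$ and $c^2=\varkappa^2WI_jI_k/w$. Then $f_1=c\varsigma'We$, $f_2=-c\varsigma'nd$ and $\varpi^2-n=2\varsigma'wW-d$. Summing over $\varsigma'$, and then over $\varsigma$, gives
\[
\frac{c^2}4\sum_\varsigma n\Big[2ed+\frac{2dk^2}{w^2}+\frac{2d^3e^2}{w^2(4w^2j-d^2)}\Big]
=\frac{c^2}4\Big[-4jw^4+\frac{4k^4-(k^2-w^4)^2}{w^2}+O(j^{-1})\Big].
\]
In $H_4$ the coefficient of $q_k^2p_j^2$ vanishes, and that of $q_j^2p_k^2$ is $\varkappa^2(jw^4-k^2w^2)$. The terms $q_jq_kp_jp_k$ have zero mean. So $H_4$ contributes $c^2(jw^4-k^2w^2)$. The total is $\frac{c^2}{4w^2}\big[(k^2-w^4)(3k^2+w^4)+O(j^{-1})\big]$, which is \eqref{Tasym}.
\end{proof}

Let $\J=\{j\in\Z\setminus\{0\}:|j|\notin\SS\}$ be the set of normal indices. Define
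\[
A=(T_{j_ij_l})_{i,l},\qquad\bb=(\bb_{j_i})_i,\qquad\cc_j=\mathrm{sign}(j)\,(T_{|j|j_i})_i\in\R^\nu,\qquad\lm_0=0,\quad\cc_0=0 .
\]
For $\ell\in\Z^\nu$ and $j,k\in\J\cup\{0\}$ put
\[
\Delta_{\ell jk}=\om^0\cdot\ell+\lm_j-\lm_k,\qquad\nabla_{\ell jk}=A\ell+\cc_j-\cc_k .
\]
Sections \ref{sec:app}--\ref{sec:NM} prove the following criterion.

\begin{theorem}\label{thm:crit}{\bf (Criterion)}
There is $K_\nu$, depending only on $\nu$, with the following property. Let $\h\in(0,\infty]$ and assume:
\begin{itemize}
\item[(H1)] $\om^0\cdot\ell\ne0$ for $0<|\ell|\le K_\nu$;
\item[(H2)] every monomial of $Z_4'$ has at least three normal indices;
\item[(H3)] $A$ and $A-\bb(\om^0)^T$ are invertible;
\item[(H4)] $(\Delta_{\ell jk},\nabla_{\ell jk})\ne(0,0)$ for all $\ell\ne0$ and $j,k\in\J\cup\{0\}$.
\end{itemize}
Then $(\h,\SS)$ is a KAM pair with $\mathsf A=A\,\diag(\pi/2\om_i^0)$, and the solutions are linearly stable.
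\end{theorem}

\begin{lemma}\label{lem:trans}{\bf (Transversality)}
Let $\mathcal I\subset(0,\infty]$ be a compact set on which (H3) holds. There are $c>0$ and a finite set of triples such that every other triple with $\ell\ne0$ satisfies
\begin{equation}\label{trans}
|\Delta_{\ell jk}|+|\nabla_{\ell jk}|\ge c\,(|\ell|+|\lm_j-\lm_k|)\qquad\forall\,\h\in\mathcal I .
\end{equation}
Hence, at a depth satisfying (H3) and (H4), \eqref{trans} holds for all triples with $\ell\neq0$, with a smaller $c$.
\end{lemma}

\begin{proof}
Put $\tilde\cc_j=\cc_j-\lm_j\bb$. Then $\tilde\cc_0=0$, and $|\tilde\cc_j|\lesssim|j|^{-1/2}$ for $j\neq0$ by \eqref{Tasym}. We have
\[
\nabla_{\ell jk}=(A-\bb(\om^0)^T)\ell+\Delta_{\ell jk}\bb+\tilde\cc_j-\tilde\cc_k,\qquad|\lm_j-\lm_k|\le|\Delta_{\ell jk}|+C|\ell| .
\]
So \eqref{trans} holds unless $|\ell|\lesssim|\tilde\cc_j|+|\tilde\cc_k|$. In that case $\ell$ and one of $j,k$ are bounded. If the other index is large, then $|\Delta_{\ell jk}|$ alone gives \eqref{trans}.
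\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:stab}]
Let first $\h=\infty$. Square roots of distinct square-free integers are rationally independent, which gives (H1). By Lemma \ref{lem:T}, $Z_4'=0$, $A=-\diag(j_i^3/4\pi)$, $\bb=0$, and $\cc_j=0$ for $j\in\J$. So (H2)--(H4) hold, and we get part (ii).

Let $\mathcal E_\SS$ be the set of finite depths at which one of (H1)--(H4) fails. Multiplied by $\pi^\nu$, the two determinants in (H3) lie in $\mathbb A$, and they do not vanish at $\h=\infty$. Hence (H3) fails on a finite set $\mathcal E'$, on which $e^\h$ is algebraic.

Let $\mathcal I$ be a compact subset of $(0,\infty]\setminus\mathcal E'$. We claim that at each point of $\mathcal E_\SS\cap\mathcal I$ one of finitely many nontrivial integer combinations of the $\Om_n$ vanishes. This is clear if (H1) fails, and it follows from Lemma \ref{lem:trans} if (H4) fails. If (H2) fails, there is a resonance $\lm_{i_1}+\dots+\lm_{i_4}=0$ with $|i_1|,|i_2|\in\SS$ which is not a product of actions. Then $i_1+i_2\ne0$, so $|\lm_{i_3}+\lm_{i_4}|$ is bounded above and away from zero on $\mathcal I$. Also $||i_3|-|i_4||\le2j_\nu$. Therefore $i_3$ and $i_4$ are bounded, and the claim follows.

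Since $\Om_n=\sqrt n\,(1-q^n+O(q^{2n}))$, a nontrivial combination is a nonzero element of $\mathbb A$: look at the least $n$ which occurs. So $\mathcal E_\SS\cap\mathcal I$ is finite, and $e^\h$ is algebraic on it. As $\infty\notin\mathcal E'$, the set $\mathcal E_\SS$ is bounded, and it can accumulate only at $0$ and at points of $\mathcal E'$.
\end{proof}

\section{Approximate solutions}\label{sec:app}

From now on $\h$ is fixed and (H1)--(H4) hold. We set
\begin{gather*}
\tau=\nu+3,\qquad b=12\tau,\qquad M=6(b+\nu+6),\qquad Q=3M+6,\\
\g=\e^{5/2},\qquad t_n=\e^{\frac14(3/2)^n},\qquad N_n=t_n^{-1/(4\tau)},\qquad N_{-1}=0 .
\end{gather*}
We also fix integers $n_0$ and $Q_*$, depending only on $\nu$, such that
\begin{equation}\label{n0}
t_{n_0}^{0.01}\le\e^{Q+10},\qquad\e^{Q_*}\le t_{n_0}.
\end{equation}
For $\xi\in\R_+^\nu$ we prescribe the frequency $\om=\om^0+\e^2A\xi$. The unknown is $U=(u,\beta)$ and the equation is
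\begin{equation}\label{F}
F(U)=(F_1,F_2)=\big(\mD u-X(u),\ \mD\beta-V(u)(\ph,x+\beta)\big)=0 .
\end{equation}
We call $U$ \emph{admissible} if $u$ is reversible and even in $x$, and $\beta$ is odd in $x$ and even in $\ph$ with $\br\beta_\ph=0$. Then $F(U)$ has the opposite parities in $\ph$. The map $F$ is regular by Lemma \ref{lem:DN}.

Let $\mL_0=\om^0\cdot\pa_\ph+\ii\,\diag(\lm_j)$. Let $\zeta^{(1)}$ be given by $\zeta^{(1)}_{\pm j_i}=\sqrt{\xi_i}\,e^{\mp\ii\ph_i}$, the other components being zero. In Birkhoff coordinates the first equation in \eqref{F} reads
\begin{equation}\label{formal}
\mL_0\zeta+\e^2A\xi\cdot\pa_\ph\zeta+Y_3(\zeta)+O(\zeta^4)=0,\qquad Y_3(\zeta)_j=\ii\,\mathrm{sign}(j)\,\pa_{\zeta_{-j}}Z_4 .
\end{equation}
The operator $\mZ=A\xi\cdot\pa_\ph+dY_3(\zeta^{(1)})$ commutes with $\mL_0$. On the tangential sites we write a variation as
\begin{equation}\label{rot}
\hat\zeta_{\pm j_i}=e^{\mp\ii\ph_i}(y_i\pm\theta_i).
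\end{equation}
For a real reversible variation, $y$ is real and even in $\ph$, while $\theta$ is imaginary and odd in $\ph$. By (H2), $\mL_0+\e^2\mZ$ acts as
\begin{equation}\label{Z}
(\theta,y)\mapsto(\mD\theta+2\ii\e^2\hat Ay,\ \mD y),\qquad
\hat\zeta_j\mapsto\mD\hat\zeta_j+\ii(\lm_j+\e^2\cc_j\cdot\xi)\hat\zeta_j\quad(j\in\J),
\end{equation}
where $\hat A=(\sqrt{\xi_i}A_{il}\sqrt{\xi_l})$ is invertible.

\begin{lemma}\label{lem:app}{\bf (Formal solution)}
There are finitely many hyperplanes such that the following holds on every closed cube $\Xi\subset\R^\nu_+$ which avoids them. There is an admissible $U_\app=\sum_{n=1}^{Q_*}\e^nU^{(n)}(\xi)$, whose coefficients are trigonometric polynomials depending smoothly on $\xi$, such that $u^{(1)}=\zeta^{(1)}$ and, for all $\s$,
\[
\|F(U_\app)\|_\s+\|\pa_\xi[F(U_\app)]\|_\s\lesssim\e^{Q_*+1}.
\]
\end{lemma}

\begin{proof}
Insert $\zeta=\sum\e^n\zeta^{(n)}$ in \eqref{formal}. By (H2), $A\xi\cdot\pa_\ph\zeta^{(1)}+Y_3(\zeta^{(1)})=0$. So the orders $2$ and $3$ only ask that $\zeta^{(2)},\zeta^{(3)}\in\ker\mL_0$. The order $n\ge4$ reads
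\[
\mL_0\zeta^{(n)}+\mZ\zeta^{(n-2)}=f_n(\zeta^{(1)},\dots,\zeta^{(n-3)}),
\]
where $f_n$ is a trigonometric polynomial. Its projection off $\ker\mL_0$ determines the part of $\zeta^{(n)}$ off the kernel. Its projection on the kernel determines the kernel part of $\zeta^{(n-2)}$, provided that $\mZ$ is invertible there.

By (H1), the tangential part of the kernel consists of constant $(\theta,y)$ in the relevant degrees. By parity the unknown is $y$ and the datum is a constant $\theta$, so we only have to invert $\hat A$. On a normal mode with $\Delta_{\ell j0}=0$, $\mZ$ is multiplication by $\ii\nabla_{\ell j0}\cdot\xi$. By (H4) this vanishes only on a hyperplane, and finitely many modes occur up to order $Q_*+2$.

Now put $u=\mathcal B(\zeta)$ and solve $F_2=0$ order by order. At each order the right side is a trigonometric polynomial which is odd in $\ph$, so (H1) suffices. We truncate at order $Q_*$ and apply Taylor's formula.
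\end{proof}

The degrees in $\ph$ of the polynomials produced here, and by the finitely many operations of Sections \ref{sec:red}--\ref{sec:nf}, are bounded in terms of $\nu$ alone. We choose $K_\nu$ larger than this bound plus one.

We fix a cube $\Xi$ and let
\[
\mG_0=\{\xi\in\Xi:|\om\cdot\ell|\ge2\g\br\ell^{-\tau}\ \ \forall\,\ell\ne0\}.
\]
Since $A$ is invertible, $|\Xi\setminus\mG_0|\lesssim\g\e^{-2}=\e^{1/2}$. We linearize $F$ at admissible points
\begin{equation}\label{ansatz}
U=U_\app(\xi)+\e^Qv,\qquad\xi\in\mG_0,\qquad\|v\|_{r,\Lm}\le1 .
\end{equation}

\begin{definition}
A quantity is $\mathcal O(\e^n)$ in a given norm if, for $r$ large enough in \eqref{ansatz}, it is bounded by $C\e^n$ and Lipschitz in $(\xi,v)$ with constant $C\e^n$. A function $f$ has an \emph{expansion of length $n$} if
\[
f=\sum_{k<n}\e^kf^{(k)}(\xi)+\mathcal O(\e^n)
\]
in every norm $\|\cdot\|_{\s,\Lm}$, where the $f^{(k)}$ are trigonometric polynomials which are smooth in $\xi$ and independent of $v$.
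\end{definition}

\begin{lemma}\label{lem:exp}
The function $U$ has an expansion of length $Q$. Regular maps which commute with translations in $(\ph,x)$ preserve the length. The operator $\mD^{-1}$ lowers it by at most $3$.
\end{lemma}

\begin{proof}
The second statement is Taylor's formula. Indeed, a multilinear map which commutes with translations sends trigonometric polynomials to trigonometric polynomials, and adds their degrees. On the polynomials $f^{(k)}$, the divisors $\om^0\cdot\ell+\e^2A\xi\cdot\ell$ stay away from zero by (H1), and we expand their inverses in $\e$. On the remainder, $\mD^{-1}$ loses $2\tau+1$ derivatives. There it has norm $\lesssim\g^{-1}$ and Lipschitz constant $\lesssim\e^2\g^{-2}=\e^{-3}$.
\end{proof}

\section{Reduction up to smoothing operators}\label{sec:red}

\begin{proposition}\label{prop:red}
Assume \eqref{ansatz}. There is a reversibility preserving $P(\ph)$ such that
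\[
P^{-1}dF_1(u)P=\mD+\ii\,\diag(d_j)+R+E,\qquad
d_{\pm j}=\pm\Big(m\Om_j+\sum_{n=1}^{M-1}m_n\Om_j^{-n}\Big)\in\R .
\]
The following holds for all $\s$ and $\s_*$, with $r$ large enough.
\begin{itemize}
\item[(a)] $(P^{\pm1}-1)f=\mathcal O(\e)$ in $\|\cdot\|_{\s,\Lm}$, uniformly for $\|f\|_{r,\Lm}\le1$.
\item[(b)] The constants $m-1$ and $m_n$ equal $\e^2$ times a smooth function of $\xi$, plus $\mathcal O(\e^3)$. Moreover $R=\e R^{(1)}(\xi)+\e^2R^{(2)}(\xi)+\mathcal O(\e^3)$ in $|\cdot|_{b+3}$.
\item[(c)] $\|Ef\|_\s\lesssim\|F(U)\|_r\|f\|_r$.
\item[(d)] The Taylor coefficients of $P$ and $R$ up to order $\e^2$ are banded, and the conjugation holds for these expansions with $E=0$.
\end{itemize}
\end{proposition}

\begin{proof}
{\sc Step 1: Lagrangian variables.}
In the unknowns $\hat\eta$ and $\hat\varsigma=\hat\psi-B\hat\eta$, the operator $dF_1(u)$ becomes \cite[Section 6.1]{BBHM}
\[
\mD+\begin{pmatrix}\pa_x\circ V&-G(\eta)\\\mathfrak a&V\pa_x\end{pmatrix},\qquad\mathfrak a=1+\mD B+VB_x .
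\]
Let $\kappa=x+\beta$ and pass to $(\kappa_x\,\kappa^*\hat\eta,\ \kappa^*\hat\varsigma)$. This preserves zero means in the first component and constants in the second. By the chain rule the operator becomes
\begin{equation}\label{Lag}
\mD+\begin{pmatrix}0&-\kappa_x\kappa^*G(\eta)(\kappa^*)^{-1}\\g&0\end{pmatrix}
-\begin{pmatrix}\pa_x\circ\frac{F_2}{\kappa_x}&0\\0&\frac{F_2}{\kappa_x}\pa_x\end{pmatrix},
\qquad g=\frac{\kappa^*\mathfrak a}{\kappa_x}.
\end{equation}
The last matrix, conjugated by the later transformations, is $E$.

If we replace $\kappa$ by $\kappa\circ\chi$, with $\chi$ independent of $\ph$, then \eqref{Lag} keeps its form, with $F_2\circ\chi$ in place of $F_2$ and $(g\circ\chi)/\chi'$ in place of $g$. We choose $\chi$ odd with $(\chi^{-1})'=m^2\br{\sqrt g}_\ph^{-2}$, where the constant $m>0$ makes the mean equal to one. Then the new coefficient, still called $g$, satisfies $\br{\sqrt g}_\ph=m$. It is even in $\ph$ and in $x$.

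By Lemma \ref{lem:DN}, $\kappa_x\kappa^*G(\eta)(\kappa^*)^{-1}-\Om^2$ has a kernel which is a regular function of $U$ and vanishes at $U=0$. In the cosine basis, multiplication by $g$ has entries $\hat g(\ell,j-k)+\hat g(\ell,j+k)$. So, up to operators of every order, we are left with
$\mD+\big(\begin{smallmatrix}0&-\Om^2\\\Op(g)&0\end{smallmatrix}\big)$.

\smallskip
{\sc Step 2: symmetrization.}
Write the two components as $\Op(g^{-1/4})\Om^{1/2}q'$ and $\Op(g^{1/4})\Om^{-1/2}p'$, and use the variables $(q'\pm\ii p')/\sqrt2$. By Lemma \ref{lem:calc} and a Neumann series, $\Op(g^{\pm1/4})$ is invertible, and its inverse is $\Op(g^{\mp1/4})$ up to every order. The operator becomes
\[
\mD+\ii\begin{pmatrix}1&0\\0&-1\end{pmatrix}\Op(\sqrt g)\Om-\begin{pmatrix}0&1\\1&0\end{pmatrix}\Op\Big(\frac{\mD g}{4g}\Big)+\cdots,
\]
where the dots stand for blocks $\Op(c)\Om^{-n}$ with $1\le n<M$ and a regular remainder of order $-M$.

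The next steps conjugate by exponentials $e^{\mW}$. We give the first block row of $\mW$; the second is fixed by reality. We expand $e^{-\mW}\mL e^{\mW}=\mL+[\mL,\mW]+\frac12[[\mL,\mW],\mW]+\cdots$ by Taylor's formula with integral remainder, for the part $\mL$ of the operator other than its remainder. In each step a bracket with $\mW$ lowers the order by at least one. By Lemma \ref{lem:calc}, the result is again $\mD$ plus finitely many blocks $\Op(c)\Om^{d}$ plus a regular remainder of order $-M$.

\smallskip
{\sc Step 3: off-diagonal terms.}
For $n=0,\dots,M-1$, let $\Op(c)\Om^{-n}$ be the leading off-diagonal term. Take $\mW$ off-diagonal with block $\Op\big(\ii c/(2\sqrt g)\big)\Om^{-n-1}$. Its bracket with the term of order one cancels $\Op(c)\Om^{-n}$, and all the other new terms have order at most $-n-1$. At the end the operator is block diagonal up to order $-M$. Its first block is $\mD+\ii\,\Op(\sqrt g)\Om$ plus terms of order at most $-1$.

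\smallskip
{\sc Step 4: order one.}
Take $\mW$ block diagonal with block $\ii\,\Op(\vartheta)\Om$, where $\vartheta=-\mD^{-1}\sqrt g$ is real and odd in $\ph$. The term of order one becomes $\ii m\Om$. The coefficient of order zero is
\[
-\tfrac12\big(\sqrt g\,D\vartheta-\vartheta D\sqrt g\big)-\tfrac14\big(\mD\vartheta\,D\vartheta-\vartheta D\mD\vartheta\big),
\]
which is odd in $\ph$.

\smallskip
{\sc Step 5: lower orders.}
For $n=0,\dots,M-1$, let $\Op(c)\Om^{-n}$ be the term of order $-n$. The generator $-\Op(\mD^{-1}c)\Om^{-n}$ replaces $c$ by $\br c_\ph$, up to lower orders. For $n=0$ this mean is zero by Step 4. For $n\ge1$ we then use $\mW=\Op(f)\Om^{1-n}$ with $f=f(x)$. Its bracket with $\ii m\Om$ is $\frac{\ii m}2\Op(Df)\Om^{-n}$ up to lower orders, and all the other brackets have lower order. We choose $f$ of zero mean such that $\frac{\ii m}2Df+\br c_\ph=\br c_{\ph,x}=:\ii m_n$.

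By reversibility, the coefficients $c$ in Steps 3 and 5 have imaginary Fourier coefficients. Hence all the generators have real entries, and the $m_n$ are real.

\smallskip
{\sc Step 6: estimates.}
Each coefficient function above is obtained from $U$ by regular maps commuting with translations, and by at most $M+1$ uses of $\mD^{-1}$. By Lemma \ref{lem:exp} it has an expansion of length $Q-3(M+1)=3$. The constants $m,m_n$ have no term in $\e$, because $U^{(1)}$ has zero mean in $\ph$.

Now regard as independent variables $\om-\om^0$, the kernel of Step 1, and the coefficient functions of all the intermediate operators and generators. We subtract from each coefficient its value at $U=0$, so that all these variables are $\mathcal O(\e)$. Then $P^{\pm1}f$ is a regular function of $U$, these variables and $f$, and $P=1$ at the origin. Likewise $R$ is a regular operator of order $-M$, which vanishes at the origin and commutes with translations in $\ph$. Taylor's formula, \eqref{conv} and the choice of $M$ give (a) and (b). Part (c) follows from \eqref{Lag}.

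The Taylor coefficients of $P$ and of $dF_1(u)$ are banded, since those of $U$ and of the generators are trigonometric polynomials. For $v=0$ we have $E=O(\e^{Q_*+1})$, and $\mG_0$ becomes dense in $\Xi$ as $\e\to0$. Comparing powers of $\e$ gives (d).
\end{proof}

\section{Normal form of the linearized operator}\label{sec:nf}

We use the variables $\theta$ and $z^\flat=(y,(z_j)_{j\in\J})$, with $(\theta,y)$ as in \eqref{rot}. The components of $y$ are labelled by $\nu$ \emph{action indices}. For such an index we put $|j|=1$, $\lm_j=0$ and $\cc_j=0$.

\begin{proposition}\label{prop:nf}
Assume \eqref{ansatz}. There is a reversibility preserving $P_1(\ph)$ such that, for all $\s,\s_*$ and $r$ large enough, $\|P_1^{\pm1}f\|_{\s,\Lm}\lesssim\|f\|_{r,\Lm}$ and
\[
P_1^{-1}dF_1(u)P_1=\begin{pmatrix}\mD&\mathcal C\\0&\mL^\flat\end{pmatrix}+E_1,\qquad
\|E_1f\|_\s\lesssim\e^{-1}\|F(U)\|_r\|f\|_r .
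\]
Here $\mL^\flat=\mD+\ii\,\diag(d_j)+R^\flat$ and $\mathcal Cz^\flat=2\ii\e^2\hat Ay+\mathcal C'z^\flat$, and both $R^\flat$ and $\mathcal C'$ are $\mathcal O(\e^3)$ in $|\cdot|_b$. The new $d_j$ vanish for action indices, and for $j\in\J$
\begin{equation}\label{dj}
d_j=\lm_j+\e^2\cc_j\cdot\xi+\tilde m\lm_j+|j|^{-1/2}\tilde d_j,
\end{equation}
where $\tilde m$ and $\tilde d_j$ are $\mathcal O(\e^3)$, uniformly in $j$.
\end{proposition}

\begin{proof}
Let $\mL=\mD+\ii\,\diag(d_j)+R$ be the operator of Proposition \ref{prop:red}, and write $d_j=\lm_j+\e^2d_j^{(2)}+\e^3d_j^{(3)}$. For a banded matrix $Y$, let $[Y]$ be its resonant part, made of the entries with $\om^0\cdot\ell+\lm_j-\lm_k=0$. Note that $[\,[\mL_0,Y]\,]=0$.

\smallskip
{\sc Step 1: the terms of order $\e$ and $\e^2$.}
The formal series $d\mathcal B(\zeta)=1+O(\e)$ conjugates $dF_1(u)$ to $\mL_0+\e^2\mZ$ modulo $\e^3$. By Proposition \ref{prop:red}(d), $\mL$ is also conjugate to $\mL_0+\e^2\mZ$ modulo $\e^3$, by a series $1+\e Y_1+\e^2Y_2$ of banded matrices. At order $\e$ we get $R^{(1)}+[\mL_0,Y_1]=0$, so $[R^{(1)}]=0$.

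On a band with $|\ell|\le K_\nu$, the nonzero divisors satisfy $|\om^0\cdot\ell+\lm_j-\lm_k|\gtrsim\br{j,k}^{-1/2}$. For $\ell=0$ this is \eqref{gap}. For $\ell\ne0$ it follows from (H1), because $\lm_j-\lm_k$ tends to $0$ or to $\pm\infty$ along the band. So there are banded $W_1,W_2$, smooth in $\xi$, with $|W_1|_{b+2}+|W_2|_{b+1}\lesssim1$ and
\[
[\mL_0,W_1]=-R^{(1)},\qquad[\mL_0,W_2]=[R']-R',\qquad R'=R^{(2)}+R^{(1)}W_1 .
\]
The map $\Upsilon=1+\e W_1+\e^2W_2$ is invertible in each norm for small $\e$, and
\[
\Upsilon^{-1}\mL\Upsilon=\mL_0+\e^2\mZ'+\ii\e^3\diag(d_j^{(3)})+\mathcal O(\e^3),\qquad
\mZ'=A\xi\cdot\pa_\ph+\ii\,\diag(d_j^{(2)})+[R'] .
\]
The remainder is estimated in $|\cdot|_b$. We use here that a commutator with $\pa_\ph$ or with the diagonal terms costs at most one power of $\br{\ell,j,k}$.

Now $\mL_0+\e^2\mZ'$ and $\mL_0+\e^2\mZ$ are conjugate modulo $\e^3$. At order $\e^2$ this gives $\mZ'-\mZ+[\mL_0,Y]=0$ for some banded $Y$. Both $\mZ$ and $\mZ'$ commute with $\mL_0$, so $\mZ'=\mZ$.

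We pass to the variables \eqref{rot} and move the finitely many tangential $d_j^{(3)}$ into the remainder. By \eqref{Z}, we obtain an operator $\mL'$ of the stated form, except that its $\theta$-columns still contain terms $\mathcal O(\e^3)$.

\smallskip
{\sc Step 2: the tangent frame.}
Let $\mathsf t_i$ be the function $\ii(\e\sqrt{\xi_i})^{-1}\pa_{\ph_i}u$, written in the current variables. Since $u=\e\zeta^{(1)}+\mathcal O(\e^2)$, Proposition \ref{prop:red}(a) shows that $\mathsf t_i$ equals the $i$-th basis vector of the $\theta$-space plus $\mathcal O(\e)$, in every norm. Differentiating $F_1$ in $\ph_i$ gives $dF_1(u)\pa_{\ph_i}u=\pa_{\ph_i}F_1$. Hence $\|\mL'\mathsf t_i\|_\s\lesssim\e^{-1}\|F(U)\|_r$.

Define $\Theta(\theta,z^\flat)=\sum_i\theta_i\mathsf t_i+(0,z^\flat)$. This map is real and preserves reversibility, and $\Theta^{\pm1}-1=\mathcal O(\e)$ in $|\cdot|_b$. We have
\[
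\mL'(\theta_i\mathsf t_i)=(\mD\theta_i)\mathsf t_i+\theta_i\mL'\mathsf t_i .
\]
So the $\theta$-columns of $\Theta^{-1}\mL'\Theta$ are those of $\mD$, up to an error which we include in $E_1$. On vectors $(0,z^\flat)$ the map $\Theta^{\pm1}$ is the identity. Therefore the other columns change only by $(\Theta^{-1}-1)(\mathcal Cz^\flat,0)$, which is $\mathcal O(\e^3)$. We let $P_1$ be the product of $P$, $\Upsilon$, \eqref{rot} and $\Theta$.
\end{proof}

\section{Almost-diagonalization and approximate inverse}\label{sec:KAM}

A triple $(\ell,j,k)$ of indices of $\mL^\flat$ is \emph{trivial} if $\ell=0$ and either $j=k$ or both $j,k$ are action indices. For a real sequence $\mu$ we consider the Melnikov conditions
\begin{equation}\tag{M$_n$}
|\om\cdot\ell+\mu_j-\mu_k|\ge\g\br{\ell,j,k}^{-\tau}\quad\text{for all nontrivial triples with }\br{\ell,j,k}\le N_n .
\end{equation}

\begin{lemma}\label{lem:KAM}{\bf (KAM iteration)}
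There is an algorithm, independent of $\Lm$ and $\s_*$, which starts from $\mu^0=d$, $R_0=R^\flat$, $\Phi_0=1$ and passes from $n$ to $n+1$ whenever $\mu^n$ satisfies {\rm(M$_n$)}. It gives reversibility preserving maps $\Phi_n$ such that
\begin{gather*}
\Phi_n^{-1}\mL^\flat\Phi_n=\mD+\ii\,\diag(\mu^n_j)+R_n,\qquad|R_n|_0\le\g t_n,\qquad|R_n|_b\le\g t_n^{-1},\\
|\Phi_n^{\pm1}-1|_1\lesssim\e^{1/8},\qquad|\mu_j^{n}-\mu_j^{n-1}|\le\g t_{n-1},\qquad|\mu_j^n-d_j|\lesssim\g/|j| .
\end{gather*}
The $\mu^n_j$ are real and odd in $j\in\J$, and they vanish for action indices. If the algorithm never stops, then $\Phi_n$ and $\mu^n$ converge.
\end{lemma}

\begin{proof}
The bounds hold for $n=0$, since $\e^3=\g\e^{1/2}\ll\g t_0$. Let $\Pi$ keep the entries with $\br{\ell,j,k}\le N_n$, and let $R_n^{\rm tr}$ be the part of $\Pi R_n$ on trivial triples. The action block of $R_n$ is a real function of $\ph$ with imaginary Fourier coefficients, so it has zero mean. Thus $R_n^{\rm tr}=\ii\,\diag(\mu_j^{n+1}-\mu_j^n)$ defines $\mu^{n+1}$ with the stated symmetries.

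On the nontrivial triples kept by $\Pi$ put
\[
\Psi_{jk}(\ell)=\frac{\ii\,(R_n)_{jk}(\ell)}{\om\cdot\ell+\mu^n_j-\mu^n_k},
\]
and put $\Psi_{jk}(\ell)=0$ elsewhere. With $\Phi_{n+1}=\Phi_n(1+\Psi)$ we get
\[
R_{n+1}=(1+\Psi)^{-1}\big((1-\Pi)R_n+R_n\Psi-\Psi R_n^{\rm tr}\big).
\]
We have $|\Psi|_{a}\le\g^{-1}t_n^{-1/4}|R_n|_a$ for $a=0,b$, and $|\Psi|_1\le t_n^{1/2}$. Since $N_n^{-b}=t_n^3$, it follows that
\[
|R_{n+1}|_0\lesssim\g\,(t_n^2+t_n^{7/4}),\qquad|R_{n+1}|_b\lesssim\g t_n^{-1}.
\]
As $t_{n+1}=t_n^{3/2}$, the induction closes. Finally $|R_n|_1\le\g t_n^{1/2}$ by interpolation, which gives the bound for $\mu_j^n-d_j$.
\end{proof}

We do not estimate derivatives along this algorithm. We compare two of its runs instead. Let $r_0$ be the index $r$ required by Proposition \ref{prop:nf} for $\s_*=0$ and $\Lm=\infty$.

\begin{lemma}\label{lem:comp}{\bf (Comparison of eigenvalues)}
Suppose that the algorithm runs $n$ steps at $(\xi,v)$ and $n'\ge n$ steps at $(\xi',v')$. Let $\varrho_j=\mu_j^n-d_j$ at the first point, and $\varrho_j'=\mu_j^{n'}-d_j$ at the second. Then
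\[
|\varrho_j-\varrho_j'|\lesssim\e^{17/8}|\xi-\xi'|+\e^3\|v-v'\|_{r_0}+\g t_n .
\]
\end{lemma}

\begin{proof}
Denote the objects of the second run by primes. Put $\Phi=\Phi_n$, $\Gamma=\Phi^{-1}\Phi'$ and $\mathcal N=(\om-\om')\cdot\pa_\ph+\ii\,\diag(d_j-d_j')$. Computing $\Phi^{-1}(\mL^\flat-\mL^{\flat\prime})\Phi'$ in two ways gives
\[
(\mD+\ii\mu^n+R_n)\Gamma-\Gamma(\mD'+\ii\mu'+R'_{n'})
=\Gamma\mathcal N+\Phi^{-1}[\mathcal N,\Phi']+\Phi^{-1}(R^\flat-R^{\flat\prime})\Phi' .
\]
Apply this identity to the $j$-th basis vector, constant in $\ph$, and take the mean of the $j$-th component. We obtain
\[
|\varrho_j-\varrho_j'|\,|\Gamma_{jj}(0)|\lesssim|[\mathcal N,\Phi']|_0+|R^\flat-R^{\flat\prime}|_0+\g t_n .
\]
Here $\Gamma_{jj}(0)=1+O(\e^{1/8})$. By \eqref{dj}, $|[\mathcal N,\Phi']|_0\lesssim(\e^2|\xi-\xi'|+\e^3\|v-v'\|_{r_0})|\Phi'-1|_1$. Finally $R^\flat=\mathcal O(\e^3)$.
\end{proof}

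\begin{lemma}\label{lem:inv}{\bf (Approximate inverse)}
For every $\s$ there is $r\ge\s$ with the following property. Assume \eqref{ansatz}, and suppose that the algorithm runs $n\ge1$ steps. Then there is a linear map $\mathbf T$, independent of $\Lm$ and with values in admissible functions, such that on functions with the appropriate symmetries
\[
\|\mathbf Tf\|_{\s,\Lm}\lesssim\e^{-10}\|f\|_{r,\Lm},\qquad\|\mathbf Tf\|_{\s}\lesssim\e^{-10}\|f\|_{r},
\]
and both $dF(U)\mathbf T-1$ and $\mathbf T\,dF(U)-1$ have norm $\lesssim\e^{-10}(t_n+\|F(U)\|_r)$ from $H^r$ to $H^\s$.
\end{lemma}

\begin{proof}
We modify $dF(U)$ into an invertible operator, and we let $\mathbf T$ be its inverse. Conjugate $dF_1$ by $P_1$ and $\Phi_n$, and drop $E_1$ and $R_n$. On the normal modes with $\br{\ell,j,1}>N_{n-1}$, replace the divisor $\om\cdot\ell+\mu_j^n$ by $\mathrm{sign}(j)$. This changes it by at most $Ct_n\br{\ell,j}^{6\tau+1}$, because $N_{n-1}^{-6\tau}=t_n$. On the other normal modes the divisor is at least $\frac\g2\br{\ell,j,1}^{-\tau}$ in modulus. This follows from (M$_{n-1}$), with $k$ an action index, and from $|\mu^n_j-\mu_j^{n-1}|\le\g t_{n-1}$.

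So the normal components are found by division. The remaining equations are
\[
\mD y=f_y,\qquad\mD\theta=f_\theta-\mathcal C\Phi_nz^\flat .
\]
Since $f_y$ is odd in $\ph$, we have $y=\mD^{-1}f_y+y_0$ with $y_0\in\R^\nu$. The mean of the second right side must vanish. This determines $y_0$, which enters it through the matrix $2\ii\e^2(\hat A+O(\e^{1/8}))$. Then $\theta$ is unique, being odd in $\ph$. The solution $\hat u$ is bounded by $C\e^{-3}$ times a higher norm of the datum.

In the second component of $dF(U)$ put $\hat\beta=\kappa_x\chi$, with $\kappa=x+\beta$. Then
\[
dF_2(U)[\hat u,\hat\beta]=\kappa_x\mD\chi+(\pa_xF_2)\chi-\kappa^*dV(u)[\hat u],
\]
and we drop the term $(\pa_xF_2)\chi$. The datum for $\mD\chi$ is odd in $\ph$, so $\chi$ is determined up to a function of $x$. That function is fixed by $\br{\kappa_x\chi}_\ph=0$. This costs one more factor $\g^{-1}$.

Thus $\mathbf T$ has norm $\lesssim\e^{-6}$, and the dropped terms have norm $\lesssim t_n+\e^{-1}\|F(U)\|_r$. All these bounds hold with a loss of derivatives independent of $S$, if $\s_*$ is large enough in terms of $\s$.
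\end{proof}

\section{Proof of Theorem \ref{thm:crit}}\label{sec:NM}

\subsection{Nash--Moser iteration}

Given $s$, let $\s=\max(r_0,s)$. Take $r$ as in Lemma \ref{lem:inv}, and so large that $F$, $dF$ and $d^2F$ are bounded from the index $r$ to the index $\s$. Take $r_1\ge r$ such that they are bounded from $r_1$ to $r$. Finally put $S=300\,r_1$.

\begin{proposition}\label{prop:NM}
For small $\e$ there are sets $\mG_0\supset\mG_1\supset\cdots$ and admissible functions $U_n=U_\app+\e^Qv_n$, defined for $\xi\in\mG_n$, with $v_n=0$ for $n\le n_0$, such that:
\begin{itemize}
\item[$(\mathcal P1)_n$] $\|F(U_n)\|_\s\le t_n$, $\ \|U_n-U_\app\|_{r_1+S}\le t_n^{-1}$, and $\|U_n-U_{n-1}\|_{2r_1}\le t_{n-1}^{0.9}$ if $n\ge1$;
\item[$(\mathcal P2)_n$] the algorithm of Lemma \ref{lem:KAM} runs $n$ steps at $(\xi,v_n)$.
\end{itemize}
The set $\mG_{n+1}$ consists of the $\xi\in\mG_n$ for which $\mu^n=\mu^n(\xi,v_n)$ satisfies
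\begin{equation}\label{Gn}
|\om\cdot\ell+\mu^n_j-\mu^n_k|\ge2\g\br{\ell,j,k}^{-\tau}
\end{equation}
for all nontrivial triples with $N_{n-1}<\br{\ell,j,k}\le N_n$.
\end{proposition}

\begin{proof}
For $n\le n_0$, $(\mathcal P1)_n$ follows from Lemma \ref{lem:app} and \eqref{n0}. Assume $(\mathcal P1)$ up to $n$ and $(\mathcal P2)$ up to $n-1$. By \eqref{n0},
\begin{equation}\label{vv}
\|v_n\|_{2r_1}\le\tfrac12,\qquad\|v_n-v_k\|_{2r_1}\le t_k^{0.8}\quad(k\le n).
\end{equation}
So \eqref{ansatz} holds with the index $r_1$ and $\Lm=\Lm_n:=2\e^{-Q}t_n^{-1}$.

\smallskip
{\sc Proof of $(\mathcal P2)_n$.}
Suppose that the algorithm runs $l<n$ steps at $(\xi,v_n)$. A nontrivial triple of size at most $N_l$ satisfies \eqref{Gn} at some step $l'\le l$, and its size is at most $N_{l'}$. By Lemma \ref{lem:comp}, \eqref{dj} and \eqref{vv}, for $|j|\le N_{l'}$,
\[
|\mu_j^l(\xi,v_n)-\mu_j^{l'}(\xi,v_{l'})|\lesssim\g\,t_{l'}^{0.8}N_{l'}^{1/2}\ll\g N_{l'}^{-\tau}.
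\]
Hence (M$_l$) holds and the algorithm continues.

\smallskip
{\sc Proof of $(\mathcal P1)_{n+1}$ for $n\ge n_0$.}
Write $t=t_n$. Since $F$ is regular, $\|F(U_n)\|_{r,\Lm_n}\lesssim1$. Thus $\|F(U_n)\|_{r+S}\lesssim t^{-1.01}$, and interpolation with $(\mathcal P1)_n$ gives
\begin{equation}\label{Fr}
\|F(U_n)\|_r\le t^{0.99}.
\end{equation}
By Lemma \ref{lem:inv} and \eqref{n0}, $f=-\mathbf TF(U_n)$ satisfies
\[
\|f\|_\s\lesssim t^{0.98},\qquad\|f\|_{\s+S}\lesssim t^{-1.02},\qquad\|F(U_n)+dF(U_n)f\|_\s\lesssim t^{1.97}.
\]
Let $\Pi$ be the Fourier truncation at frequency $t^{-1/(40r_1)}$, and put $U_{n+1}=U_n+\Pi f$. Then
\[
\|\Pi f\|_{2r_1}\lesssim t^{0.93},\qquad\|\Pi f\|_{r_1+S}\lesssim t^{-1.05},\qquad\|(1-\Pi)f\|_r\lesssim t^2 .
\]
Taylor's formula gives $\|F(U_{n+1})\|_\s\lesssim t^{1.97}+t^2+t^{1.86}$. Since $t_{n+1}=t^{1.5}$, we get $(\mathcal P1)_{n+1}$.
\end{proof}

\subsection{Measure estimates}

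\begin{lemma}\label{lem:lip}
For $\xi,\xi'\in\mG_n$ we have $\|v_n(\xi)-v_n(\xi')\|_\s\lesssim|\xi-\xi'|+t_n^{0.8}$.
\end{lemma}

\begin{proof}
We may assume $n>n_0$. Let $f=\e^Q(v_n(\xi')-v_n(\xi))$, so that $\|f\|_{2r_1}\lesssim t_{n_0}^{0.9}$. Consider $F(U_\app(\xi)+\e^Qv)$ as a function of $\xi\in\Xi$, with $v=v_n(\xi')$ frozen. By Lemma \ref{lem:app} and $(\mathcal P1)$, its derivative is $O(t_{n_0}^{0.9})$ in $H^r$. Using \eqref{Fr} at both points and Taylor's formula, we get
\[
\|dF(U_n(\xi))f\|_r\lesssim t_n^{0.99}+t_{n_0}^{0.9}|\xi-\xi'|+\|f\|_{r_1}^2 .
\]
By interpolation, $\|f\|_{r_1}^2\le\|f\|_0\|f\|_{2r_1}\lesssim t_{n_0}^{0.9}\|f\|_\s$. Now apply $\mathbf T$, which is also an approximate left inverse:
\[
\|f\|_\s\lesssim\e^{-10}\big(t_n^{0.99}+t_{n_0}^{0.9}|\xi-\xi'|+t_{n_0}^{0.9}\|f\|_\s\big).
\]
By \eqref{n0} we can absorb the last term and divide by $\e^Q$.
\end{proof}

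\begin{proposition}\label{prop:meas}
The set $\mG_\infty=\bigcap_n\mG_n$ has a complement in $\Xi$ of outer measure $O(\e^{1/2})$.
\end{proposition}

\begin{proof}
Fix a nontrivial triple, and let $n$ be the step at which it is tested. Let $\mathcal R$ be the set of $\xi\in\mG_n$ at which \eqref{Gn} fails for it. By \eqref{dj}, \eqref{Tasym} and Lemma \ref{lem:KAM},
\[
\mu_j^n=(1+\e^2\bb\cdot\xi+\tilde m)\lm_j+O(\e^2|j|^{-1/2}).
\]
If $\ell=0$, then $\mathcal R$ is empty by \eqref{gap}.

Let $\ell\ne0$ and $\mathfrak m=|\ell|+|\lm_j-\lm_k|\ge1$. The divisor in \eqref{Gn} equals $\Delta_{\ell jk}+O(\e^2\mathfrak m)$. So, if $\mathcal R$ is not empty, \eqref{trans} gives $|\nabla_{\ell jk}|\gtrsim\mathfrak m$. For $\xi,\xi'\in\mathcal R$, formula \eqref{dj} and Lemmas \ref{lem:comp} and \ref{lem:lip} yield
\[
\e^2|\nabla_{\ell jk}\cdot(\xi-\xi')|\lesssim\g\br{\ell,j,k}^{-\tau}+\mathfrak m\big(\e^{17/8}|\xi-\xi'|+\g t_n^{0.8}\big).
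\]
Here $t_n^{0.8}\le N_n^{-\tau}\le\br{\ell,j,k}^{-\tau}$. The inequality extends to the closure $\overline{\mathcal R}$. Hence every line parallel to $\nabla_{\ell jk}$ meets $\overline{\mathcal R}$ in a set of diameter $\lesssim\g\e^{-2}\br{\ell,j,k}^{-\tau}$. By Fubini's theorem, $|\overline{\mathcal R}|\lesssim\e^{1/2}\br{\ell,j,k}^{-\tau}$.

Each triple is tested once, and $\tau>\nu+2$. Summing over the triples and adding $|\Xi\setminus\mG_0|$ proves the proposition.
\end{proof}

\subsection{Conclusion}

Let $\xi\in\mG_\infty$. By $(\mathcal P1)$, the $U_n$ converge in $H^{2r_1}$ to an admissible solution $U_\infty$ of \eqref{F}, and $u=\e\zeta^{(1)}+O(\e^2)$ in $H^s$. Put $a_i=\e\sqrt{2\om_i^0\xi_i/\pi}$. By \eqref{z}, the function $u$ and the Diophantine frequency $\om=\om^0+\e^2A\xi$ are as in Definition \ref{def:pair} when $\e$ is small.

The set $\{a\in\R_+^\nu:|a|<\e\}$ corresponds to a bounded open set of $\xi$ which does not depend on $\e$. Finitely many cubes $\Xi$ cover it up to an arbitrarily small measure. By Proposition \ref{prop:meas}, the amplitudes not obtained in this way have outer density zero at the origin. So the others contain a Borel set of density one.

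It remains to prove stability. The constructions of Sections \ref{sec:red}--\ref{sec:KAM} with $\Lm=\infty$ involve only $\|v\|_r$, so they extend by continuity to $U_\infty$. There $E_1=0$, and the proof of $(\mathcal P2)$ shows that the algorithm never stops. Thus the linearized equations become
\[
\dot\theta=-(\mathcal C\Phi_\infty)(\om t)\,z^\flat,\qquad\dot y=0,\qquad\dot z_j=-\ii\mu_j^\infty z_j\quad(j\in\J),
\]
with $\mu_j^\infty$ real. The change of variables is an isomorphism, uniformly in $\ph$, between the norm $(\sum|j|^{2s}|z_j|^2)^{1/2}$ and $\|\cdot\|_*$. Indeed, Steps 1 and 2 of Section \ref{sec:red} produce the norm $\|\cdot\|_*$. The exponentials are bounded by the proof of Lemma \ref{lem:calc}(iii) at fixed $\ph$, and the remaining factors by their norms $|\cdot|_0$. The $\theta$-directions correspond to the vectors $\pa_{\ph_i}u$, and the norm of $z^\flat(t)$ is constant. This is the stability stated in Theorem \ref{thm:stab}, and the proof of Theorem \ref{thm:crit} is complete. \qed

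\end{document}
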